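\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\pM}{\partial M}
\newcommand{\mc}{\mathcal}
\newcommand{\D}{\mathsf D}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The best decay rate for boundary damping]{The Best Decay Rate for Waves Damped on Part of the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation on a compact manifold with the absorbing boundary condition $\partial_\nu u+a\,\partial_tu=0$, where $a\geq 0$ is smooth and may vanish on part of the boundary. No convexity is required, only that geodesics have finite order contact with the boundary. When $a$ is flat at its zeros, we prove the analog of Lebeau's formula for interior damping: the best exponential decay rate is the minimum of the spectral gap and a Sabine rate, the slowest rate of absorption along generalized billiard trajectories. For strictly convex boundaries the formula holds for every smooth $a\geq 0$.

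The uniform Lopatinskii condition fails where $a=0$. We replace the missing trace estimates by a boundary layer multiplier, and obtain the absorption along both reflected and gliding rays from a single balance of momentum.
\end{abstract}
\maketitle

\section{Introduction}

Sound in a room dies out because the walls absorb it, and usually only some of the walls do so. We ask how the rate of decay depends on the shape of the room and the placement of the absorbing material.

Let $M$ be a smooth, compact, connected Riemannian manifold of dimension at least two, with nonempty boundary and outward unit normal $\nu$. Let $0\leq a\in C^\infty(\pM)$, $a\not\equiv 0$. Our model is
\begin{equation}\label{eq:wave}
(\partial_t^2-\Delta)u=0\ \text{ in }M,\qquad \partial_\nu u+a\,\partial_tu=0\ \text{ on }\pM.
\end{equation}
Give $\mathbf H=(H^1(M)/\mathbb C)\times L^2(M)$ the energy norm. Then \eqref{eq:wave} is solved by the contraction semigroup generated by $A(u_0,u_1)=(u_1,\Delta u_0)$. The domain of $A$ is defined by $u_0\in H^2$, $u_1\in H^1$, $\partial_\nu u_0+au_1=0$, and its resolvent is compact. Define the \emph{best decay rate} and the \emph{spectral gap} by
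$$\alpha:=-\lim_{t\to\infty}t^{-1}\log\|e^{tA}\|,\qquad \mc D:=\inf\{-\Re z:\ z\in\operatorname{Spec}A\}.$$
The best rate for the energy is $2\alpha$. Clearly $\alpha\leq\mc D$.

Wave packets suggest a second restriction on $\alpha$. If a plane wave meets the boundary and $\theta\in(0,1]$ is the cosine of its angle with the normal, then its amplitude is multiplied by
\begin{equation}\label{eq:R}
R=\frac{\theta-a}{\theta+a}.
\end{equation}
Let $\kappa\in C^\infty(S^*\pM)$ be the normal curvature of $\pM$, with $\kappa=1$ for the unit ball. A nearly tangent packet on a convex wall is reflected at intervals of about $2\theta/\kappa$, and if $a>0$ then $-\log|R|\approx 2\theta/a$. A gliding ray should therefore be damped at the rate $\kappa/a$.

We assume throughout that
\begin{equation}\label{eq:finite}
\kappa\text{ vanishes to at most finite order along each geodesic of }\pM.
\end{equation}
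This is the usual hypothesis that no geodesic of $M$ has infinite order contact with $\pM$. It makes the generalized billiard flow $\varphi_t$ well defined (see Section \ref{s:flow}). For the ray starting at $\rho$, let $t_j$ be the times of transversal reflection and $R_j$ the corresponding values of \eqref{eq:R}. Let $\Gamma_T$ be the set of times in $(0,T)$ at which the ray glides over $\{a>0\}$. Put
\begin{equation}\label{eq:W}
\begin{gathered}
W_T(\rho):=\prod_{0<t_j<T}|R_j|\ \exp\Big(-\int_{\Gamma_T}\frac{\kappa}{a}\,dt\Big)\in[0,1],\\
\mc S:=-\lim_{T\to\infty}T^{-1}\log\sup_\rho W_T(\rho).
\end{gathered}
\end{equation}
The limit exists in $[0,\infty]$ because $\sup W_T$ is submultiplicative. We call $\mc S$ the \emph{Sabine rate}, after \cite{Sabine}. The integral in \eqref{eq:W} may diverge. Thus \eqref{eq:W} predicts that a ray gliding along a strictly convex wall is completely absorbed when it crosses the edge of the damped region.

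Bardos--Lebeau--Rauch \cite{BLR} proved that $\alpha>0$ under a geometric control condition. For damping in the \emph{interior}, Lebeau \cite{Leb} computed the best rate under \eqref{eq:finite}: it is the minimum of the spectral gap and the least long time average of the damping along rays. Klein \cite{Klein} extended this to systems on closed manifolds. For damping on the boundary, the one dimensional problem was treated by Cox--Zuazua \cite{CZ}. Koch--Tataru \cite{KT} described the essential spectral radius of hyperbolic semigroups by transporting defect measures; see also \cite{BL,GLS} for transport at absorbing boundaries. As far as we know, these results on absorption rely on the uniform Lopatinskii condition, which for \eqref{eq:wave} means that $a>0$ everywhere. Galkowski \cite[Theorem 3]{Gal} proved a Sabine law for the high frequency eigenvalues when $a>0$ and $M$ is a strictly convex Euclidean domain. We claim no novelty for $a>0$. Our concern is the situation of \cite{BLR}, in which only part of the boundary absorbs.

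Our first theorem holds for every smooth $a\geq0$.

\begin{theorem}[Sabine law]\label{t:upper}
Let $\beta_0<\mc S$. Then $A$ has finitely many eigenvalues in $\Re z\geq-\beta_0$, and $(A-z)^{-1}$ is uniformly bounded for large $|z|$ in this half plane. If $\Pi$ is the spectral projection onto these eigenvalues, then
$$\|e^{tA}(I-\Pi)\|\leq Ce^{-\beta_0t},\qquad t\geq0.$$
In particular, $\alpha\geq\min(\mc D,\mc S)$.
\end{theorem}

Our second theorem shows that this is sharp.

\begin{theorem}[Best decay rate]\label{t:main}
Suppose that either
\begin{enumerate}
\item[(i)] $a$ vanishes to infinite order at each of its zeros, or
\item[(ii)] $\kappa>0$ on $S^*\pM$.
\end{enumerate}
Then for $t>0$ the essential spectral radius of $e^{tA}$ is $e^{-t\mc S}$, and
$$\alpha=\min(\mc D,\mc S).$$
\end{theorem}

\begin{remark}
Condition (i) is automatic if the reflecting part of the boundary, $\{a=0\}$, is the closure of its interior. If neither (i) nor (ii) holds, we prove only that $\min(\mc D,\mc S)\leq\alpha\leq\min(\mc D,\mc S')$, where $\mc S'$ is defined as in \eqref{eq:W} using rays with no glancing points. We do not treat infinite order contact.
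\end{remark}

\subsection*{Outline of the article}
In Section \ref{s:prelim} we review the generalized flow and prove a H\"older stability estimate for it. In Section \ref{s:measures} we derive balance laws for the energy and normal momentum of a defect measure, and show that no mass sticks to concave parts of the boundary. Section \ref{s:free} integrates these laws along rays and proves Theorem \ref{t:upper}. In Section \ref{s:sharp} we approximate a generalized ray by transversally reflected rays which lose hardly any more energy, and deduce Theorem \ref{t:main}. Appendix \ref{s:model} treats the ball.

\section{Preliminaries}\label{s:prelim}

\subsection{The generalized billiard flow}\label{s:flow}
In a collar of $\pM$, let $x\in[0,x_0)$ be the distance to $\pM$, let $\xi$ be dual to $x$, and let $y\in T^*\pM$. Then $S^*M=\{\xi^2=r(x,y)\}$, and the geodesic vector field is
$$X=\xi\partial_x+f\partial_\xi+Y_x,\qquad f:=\tfrac12\partial_xr,\qquad Y_x:=-\tfrac12H_{r(x,\cdot)}.$$
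Write $r_0=r(0,\cdot)$. Over $\pM$ we have $\theta=\sqrt{r_0}$. The hyperbolic, glancing and diffractive sets over $\pM$ are
$$\mc H=\{r_0>0\},\qquad \mc G=\{r_0=0\},\qquad \mc G_d=\mc G\cap\{f>0\}.$$
On $\mc G$ we have $\kappa=-f$.

Choose finitely many functions which embed $M$, and finitely many vector fields which generate the module of vector fields tangent to $\pM$. Viewed as functions on $S^*M$, they form a smooth map $\Psi:S^*M\to\mathbb R^N$. It is an embedding over the interior, and is equivalent to $(x,y,x\xi)$ near the boundary. Its image $\Sigma$ is the compressed cosphere bundle. On $\Sigma\setminus\mc H$ we have the bounded Borel vector field $V:=X\Psi$.

We recall the following from Melrose--Sj\"ostrand \cite{MS}; see also \cite[Section 24.3]{Hor}. Under \eqref{eq:finite}, a unique generalized ray $t\mapsto\varphi_t(\rho)$ passes through each $\rho\in\Sigma$. On a bounded time interval, it consists of finitely many interior geodesic segments and gliding segments, joined tangentially or by transversal reflection. Gliding segments are geodesics of $\pM$ on which $\kappa\geq0$.

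More precisely, suppose that the ray is glancing at $t=0$, and let $y_0(t)$ be the geodesic of $\pM$ through that point. By \eqref{eq:finite},
\begin{equation}\label{eq:f0}
f_0(t):=f(0,y_0(t))=c_0t^k+O(t^{k+1}),\qquad c_0\neq0,\quad k\geq0.
\end{equation}
On a side of $t=0$ where $f_0<0$, the ray glides. On a side where $f_0>0$, it is a geodesic of $M$ and
\begin{equation}\label{eq:leave}
x(t)\geq c|t|^{k+2}.
\end{equation}

In the collar, the normal momentum along the ray from $\rho$ therefore satisfies
\begin{equation}\label{eq:newton}
d\xi=f\,dt+dm_\rho,\qquad m_\rho:=\sum_j2\theta_j\delta_{t_j}+\kappa\,1_{\mathrm{gliding}}\,dt.
\end{equation}
We call a ray \emph{broken} if it has no glancing points. Almost every ray is broken, since the rays which reach $\mc G$ after finitely many reflections fill a countable union of smooth images of $\mc G\times\mathbb R$. Invariance of Liouville measure gives Santal\'o's formula: for $F\geq0$,
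\begin{equation}\label{eq:santalo}
\int_{S^*M}\sum_{0<t_j<T}F(y(t_j))\,d\rho=T\int_{\{r_0>0\}}F\,dy.
\end{equation}

\subsection{Dynamics near glancing}
Call a Lipschitz curve $\gamma$ in $\Sigma$ a \emph{weak ray} if $\gamma(t)\notin\mc H\cup\mc G_d$ and $\dot\gamma(t)=V(\gamma(t))$ for almost every $t$. Generalized rays are weak rays. The next lemma is a quantitative form of the uniqueness argument in \cite{MS,Hor}.

\begin{lemma}\label{l:holder}
Given $\rho\in\Sigma$ and $T>0$, there are $C,c>0$ such that every weak ray $\gamma$ on $[0,T]$ satisfies
$$\sup_{0\leq t\leq T}|\gamma(t)-\varphi_t(\rho)|\leq C|\gamma(0)-\rho|^{c}.$$
In particular, every weak ray is a generalized ray, and $\varphi$ is continuous.
\end{lemma}

\begin{proof}
Estimates of this form can be composed. So it suffices, for each time $t_*$, to prove one on $[t_*,t_*+\tau]$ and one on $[t_*-\tau,t_*]$ for all small $\tau$. Take $t_*=0$, and let $\delta>0$ be a small upper bound for the distance at the left endpoint.

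In the interior, a weak ray is a geodesic. In the collar, almost everywhere,
$$\dot x=\xi,\qquad\dot y=Y_x(y),\qquad\dot r=2f\xi.$$
Hence $p:=|\xi|=\sqrt r$ and $e:=p^2/2-fx$ are Lipschitz, and
\begin{equation}\label{eq:pe}
|\dot p|\leq|f|,\qquad\dot e=-\dot f\,x.
\end{equation}

We also note that $\gamma$ meets the boundary at most once in any interval on which $p>0$ throughout, or $f>0$ throughout. Indeed, $x$ is then strictly monotone or convex on each component of $\{x>0\}$, so it cannot vanish at both ends of one. Thus $\{x=0\}$ is connected, and it has measure zero by the definition of a weak ray. This gives a Lipschitz estimate near interior and hyperbolic points.

Now suppose that the reference ray is glancing at $t=0$. With the notation \eqref{eq:f0}, put
$$\omega:=x+|y-y_0|,\qquad s:=\delta^{1/(2k+4)}.$$
Since $f=f_0+O(\omega)$ and $\dot f=\dot f_0+O(\omega+p)$, for small $t$ we have
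\begin{equation}\label{eq:ratio}
f=c_0t^k(1+O(t)),\qquad \dot f/f=k/t+O(1)
\end{equation}
whenever $\omega=O(|t|^{k+2})$ and $p=O(|t|^{k+1})$.

\emph{The interval $[0,\tau]$.} We have $\dot\omega\leq p+C\omega$ and $\dot p\leq Ct^k+C\omega$, with $\omega(0)+p(0)^2\leq C\delta$. By Gronwall's inequality,
$$p\leq C(s^{k+2}+t^{k+1}),\qquad\omega\leq C(s^{k+2}+t^{k+2}).$$
So \eqref{eq:ratio} holds on $[s,\tau]$.

If $c_0<0$, then $\dot e\leq(k/t+C)e$ there, and $e(s)\leq Cs^{2k+2}$. Hence $e\leq Cs^{k+2}t^k$. It follows that $x\leq Cs^{k+2}$, and then that $\omega\leq Cs^{k+2}$, on $[0,\tau]$. Since the reference ray glides, this is the required bound.

If $c_0>0$, then $\gamma$ meets the boundary at most once in $[s,\tau]$. Its normal speed there is at most $p(s)$, because $\dot\xi=f>0$ beforehand. Thus $\gamma$ is $O(s)$ close to the reference geodesic in $S^*M$ up to time $s$, and afterwards is a geodesic with at most one jump of size $O(s)$. It remains $O(s)$ close.

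\emph{The interval $[-\tau,0]$.} Weak rays have bounded speed, so it is enough to consider $[-\tau,-s]$. If the reference ray is interior, then by \eqref{eq:leave} a geodesic $O(\delta)$ close to it does not reach $\pM$ in this interval, and we are done.

If the reference ray glides, then $e(-\tau)\leq C\delta$. As long as $\omega\leq|t|^{k+2}$ and $p\leq|t|^{k+1}$, equations \eqref{eq:pe} and \eqref{eq:ratio} give $\dot e\leq Ce$, since $t<0$. Thus $p\leq Cs^{k+2}$ and $x\leq C\delta|t|^{-k}\leq Cs^{k+4}$, and hence $\omega\leq Cs^{k+4}$. For small $\delta$ these improve the assumed bounds, so they hold up to $t=-s$.
\end{proof}

\subsection{Decomposition into curves}
For an oriented simple Lipschitz curve $\gamma$, let $[\gamma]$ denote its unit tangent times arc length. We use Smirnov's theorem \cite[Theorem C]{Smi} in the following form.

\begin{lemma}\label{l:smirnov}
Let $\mathbf T$ be a compactly supported $\mathbb R^{1+N}$-valued measure on $\mathbb R_t\times\mathbb R^N$ whose divergence is a finite measure. Suppose that its $t$ component is at least $c|\mathbf T|$, $c>0$. Then there is a finite measure $\eta$ on curves such that
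$$\mathbf T=\int[\gamma]\,d\eta,\qquad|\mathbf T|=\int|[\gamma]|\,d\eta.$$
The initial and terminal points are distributed according to the positive and negative parts of $\operatorname{div}\mathbf T$, respectively.
\end{lemma}

In general there is also a divergence free summand with the same direction as $\mathbf T$. Here it vanishes, as one sees by pairing it with $dt$. The two identities imply that almost every curve is tangent to the direction of $\mathbf T$ almost everywhere. For related uses of the continuity equation in control theory, see \cite{BDL}.

\section{Defect measures at an absorbing boundary}\label{s:measures}

In this section and the next, we consider a sequence with $h\to0$ and
\begin{equation}\label{eq:seq}
z=-ih^{-1}-\beta_h,\quad\beta_h\to\beta\geq0,\quad\|U\|_{\mathbf H}=1,\quad\|(A-z)U\|_{\mathbf H}\to0.
\end{equation}
Our goal is to show that $\beta\geq\mc S$. We pass to subsequences freely. We refer to \cite{Zw} for the semiclassical calculus, and to \cite{GL,Mil} for the use of tangential defect measures at a boundary.

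\subsection{Reduction to a stationary problem}
Write $U=(u_0,u_1)$ and $(A-z)U=(F_0,F_1)$, and let
$$\mathfrak b(u,\phi):=h^2\la\nabla u,\nabla\phi\ra_M+h^2z\la au,\phi\ra_{\pM}.$$
For all $\phi\in H^1$,
$$\mathfrak b(u_1,\phi)+h^2z^2\la u_1,\phi\ra=h^2\la\nabla F_0,\nabla\phi\ra-h^2z\la F_1,\phi\ra.$$
By the trace inequality $h\|u\|^2_{\pM}\leq C\|u\|_{H^1_h}^2$, the form $\mathfrak b+\la\cdot,\cdot\ra$ is uniformly coercive on $H^1_h$. So there is $\tilde u=o_{H^1_h}(h)$ with $\mathfrak b(\tilde u,\phi)+\la\tilde u,\phi\ra=h^2\la\nabla F_0,\nabla\phi\ra$. Then $v:=u_1-\tilde u$ lies in $H^2$ and solves
\begin{equation}\label{eq:v}
(-h^2\Delta-1+2i\beta h)v=o_{L^2}(h),\qquad\partial_\nu v+zav=0.
\end{equation}

Pair \eqref{eq:v} with $v$. The real part gives $\|h\nabla v\|\leq C\|v\|+o(1)$. Since $z\nabla u_0=\nabla u_1-\nabla F_0$, it follows that $\|v\|$ is bounded below, and we normalize $\|v\|=1$. Using also the imaginary part,
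\begin{equation}\label{eq:apriori}
\|v\|_{H^1_h}+\|\sqrt a\,v\|_{\pM}+h^{1/2}\|v\|_{\pM}\leq C.
\end{equation}

Write the volume form in the collar as $J\,dx\,dS$. Put $w=J^{1/2}v$ and $\D=-ih\partial_x$. Then
\begin{equation}\label{eq:w}
\D^2w=L(x)w-2i\beta hw+hG,\qquad\D w|_{x=0}=(-a+O(h))w|_{x=0},
\end{equation}
where $G\to0$ in $L^2$. Here $L(x)$ is a second order semiclassical differential operator on $\pM$, symmetric on $L^2(dS)$, with principal symbol $r(x,\cdot)$. From now on, inner products and norms of $w$ are taken in $L^2(\pM)$ at fixed $x$, and a prime denotes $\partial_x$.

\subsection{Flux and pressure}
Let $Q=Q(x)$ be a self-adjoint quantization of a real symbol $q(x,y)$ compactly supported in $y$, or else a real function of $x$ alone. Define
$$\mc F_Q:=\Re\la Q\D w,w\ra,\qquad\mc P_Q:=\tfrac12\la Q\D w,\D w\ra+\tfrac12\Re\la QLw,w\ra.$$
Let $Q^\flat:=\frac{i}{2h}[Q,L]+2\beta Q$, which has principal symbol $Y_xq+2\beta q$. Differentiating and using \eqref{eq:w}, we obtain
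\begin{align}
(\mc F_Q)'&=\mc F_{Q'}+\Re\la Q^\flat w+iQG,w\ra,\label{eq:flux}\\
(\mc P_Q)'&=\mc P_{Q'}+\tfrac12\Re\la QL'w,w\ra+\Re\la Q^\flat w+iQG,\D w\ra.\label{eq:press}
\end{align}
If $Q$ is independent of $x$ and $\mc N_Q:=\la Qw,w\ra$, then also
\begin{equation}\label{eq:lagr}
\mc P_Q=\la Q\D w,\D w\ra-\tfrac{h^2}{4}\mc N_Q''-\tfrac h2\Re\la QG,w\ra.
\end{equation}

Since $a\geq0$ is smooth, $\sqrt a$ is Lipschitz. Schur's test then gives $[\sqrt a,Q]=O_{L^2\to L^2}(h)$. By \eqref{eq:apriori} and \eqref{eq:w}, at $x=0$ we have
\begin{equation}\label{eq:bdry}
\la Q\D w,w\ra=-\la Q\sqrt a\,w,\sqrt a\,w\ra+O(h^{1/2})+O(h\|w(0)\|^2).
\end{equation}
In particular,
\begin{equation}\label{eq:N0}
h^2|\mc N_Q(0)|+h^2|\mc N_Q'(0)|=O(h).
\end{equation}

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. We write $o_\e(1)$ for a quantity which tends to zero when we take first $\limsup_{h\to0}$ of its modulus, and then $\e\to0$.

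\begin{lemma}\label{l:mu}
We have
\begin{equation}\label{eq:nonormal}
\int_0^{\e}\|\D w\|^2dx=o_\e(1),\qquad h\|w(0)\|^2\to0.
\end{equation}
There is a probability measure $\mu$ on $S^*M$, with $\mu(\mc H)=0$, which extends the interior defect measure of $v$ and satisfies
\begin{equation}\label{eq:mu}
\int\la Q\D^jw,\D^kw\ra\,dx\to\int q\,\xi^{j+k}d\mu,\qquad j,k\in\{0,1\},
\end{equation}
for all $q\in C_c^\infty([0,x_0)\times T^*\pM)$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:press} with $Q=b(x):=x\chi(x/\e)$. Since $b(0)=0$ and $b=O(\e)$, we get $\int b'\mc P_1\,dx=O(\e)$. By \eqref{eq:lagr} and \eqref{eq:N0},
$$\int b'\|\D w\|^2dx=O(\e)+o(1)\quad\text{as }h\to0.$$
As $\e\to0$, $b'$ converges boundedly to the indicator function of $\{0\}$. So the weak limit of $\|\D w\|^2dx$ has no atom at $0$, which is the first claim in \eqref{eq:nonormal}. The second follows by integrating $h\partial_x(\chi(x/\e)\|w\|^2)$.

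The left sides of \eqref{eq:mu} converge to $\int q\,d\mu_{jk}$ for a nonnegative Hermitian matrix of measures $(\mu_{jk})$. By the $H^1_h$ bound, no mass of $v$ escapes to infinite frequency. In $x>0$, interior ellipticity shows that $\mu_{jk}$ is the projection of $\xi^{j+k}$ times the interior defect measure. On $x=0$, \eqref{eq:nonormal} gives $\mu_{11}=0$, and hence $\mu_{01}=0$.

Finally, integrating \eqref{eq:lagr} against test functions of $x$ and using \eqref{eq:N0}, we find $\mu_{11}=r\mu_{00}$. So $1_{x=0}\,\mu_{00}$ is carried by $\mc G$. We add it to the interior measure, at $\xi=0$.
\end{proof}

Let $\sigma$ be the defect measure of $\sqrt a\,v|_{\pM}$ on $T^*\pM$. It records the absorbed energy. We regard $\mu$ also as a measure on $\Sigma$.

\begin{lemma}\label{l:balance}
The measure $\sigma$ is carried by $\{r_0\geq0\}=\Sigma\cap\{x=0\}$, and
\begin{equation}\label{eq:energy}
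\int(V\cdot\nabla F+2\beta F)\,d\mu=\int F\,d\sigma,\qquad F\in C^1(\mathbb R^N).
\end{equation}
If $q\in C_c^\infty([0,x_0)\times T^*\pM)$ and the support of $q|_{x=0}$ lies over $\{a>0\}$, then
\begin{equation}\label{eq:momentum}
\int(X+2\beta)(q\xi)\,d\mu=-\int q\,\frac{a^2+\theta^2}{2a}\,d\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{eq:flux}, and use \eqref{eq:bdry} and Lemma \ref{l:mu}. For every $q\in C_c^\infty([0,x_0)\times T^*\pM)$ this gives
\begin{equation}\label{eq:tang}
\int(X+2\beta)q\,d\mu=\int q\,d\sigma.
\end{equation}
Taking $q$ supported in $\{r<0\}$ proves the first claim.

Integrating \eqref{eq:press} shows that the left side of \eqref{eq:momentum} equals $-\lim\mc P_Q(0)$. Over compact subsets of $\{a>0\}$, $w(0)$ is bounded in $L^2$ and has defect measure $\sigma/a$, while $\D w(0)=-aw(0)+o(1)$. This proves \eqref{eq:momentum}. When $q|_{x=0}=0$, we take $Q(0)=0$.

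It suffices to prove \eqref{eq:energy} for polynomial $F$. Using $\xi^2=r$, we can then write $F\circ\Psi=q_0(x,y)+xq_1(x,y)\xi$ in the collar. Now use a partition of unity. Apply \eqref{eq:tang} and \eqref{eq:momentum} near the boundary, and the standard identity $\int(X+2\beta)q\,d\mu=0$ for symbols supported in the interior.
\end{proof}

\subsection{Diffractive points}
Equation \eqref{eq:energy} still allows mass to creep along a concave wall. For the Dirichlet problem this is excluded by the sign of $\mc P_Q(0)$; see \cite{BL} for other boundary conditions. Near $\{a=0\}$ we have no such sign and no $L^2$ bound on $w(0)$. We use instead a multiplier which vanishes at the boundary and rises on the scale $h^{2/3}$.

\begin{lemma}\label{l:diff}
$\mu(\mc G_d)=0$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(T^*\pM)$ be real, with $f(x,\cdot)\geq c>0$ on its support for small $x$. Let $\Lambda$ be a self-adjoint quantization of $\psi\chi(r_0/\e)$, and put $\mc N:=\|\Lambda w\|^2$. Fix a smooth nondecreasing function $B$ with $B(s)=s$ on $[0,2]$ and $B=3$ on $[4,\infty)$. Then $|B'''|\leq C_0B$. Choose $K$ with $C_0/(4K^3)\leq c/2$, and let
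$$\ell:=Kh^{2/3},\qquad b(x):=B(x/\ell)\chi(x/\e),\qquad Q:=b(x)\Lambda^2.$$
Since $Q(0)=0$, the right side of \eqref{eq:press} has integral zero. We estimate its three terms, starting from the last.

Since $Y_xr_0=O(x)$, the principal symbol of $(\Lambda^2)^\flat$ is bounded on $x\leq2\e$, uniformly in $\e$. By \eqref{eq:nonormal}, the last term contributes $o_\e(1)$. By the sharp G\aa rding inequality, the second contributes at least $c\int b\,\mc N\,dx+o_\e(1)$.

In the first term, $b'=\ell^{-1}B'(x/\ell)+3\e^{-1}\chi'(x/\e)$ for small $h$. On the support of the symbol, $\xi^2=r=O(\e)$. So by \eqref{eq:mu}, the contribution of $\chi'$ has a limit bounded by $C\mu(\e\leq x\leq2\e)$, and is $o_\e(1)$. By \eqref{eq:lagr}, \eqref{eq:N0} and $B''(0)=0$, the contribution of $B'$ is
$$\frac1\ell\int B'(x/\ell)\|\Lambda\D w\|^2dx-\frac1{4K^3}\int B'''(x/\ell)\,\mc N\,dx+O(h/\ell).$$
By the choice of $K$, the middle term here is absorbed. We conclude that
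$$\frac1\ell\int_0^{2\ell}\|\Lambda\D w\|^2dx+\frac c2\int_\ell^\e\mc N\,dx=o_\e(1).$$

Comparing $\Lambda w(x)$ with $\Lambda w(x+\ell)$ gives
$$\int_0^\ell\mc N\,dx\leq2\int_\ell^{2\ell}\mc N\,dx+\frac{2K^3}{\ell}\int_0^{2\ell}\|\Lambda\D w\|^2dx.$$
Therefore $\int_0^\e\mc N\,dx=o_\e(1)$, and so $\int_{\mc G}\psi^2d\mu=0$.
\end{proof}

\section{Dynamical eigenvalue free regions}\label{s:free}

\subsection{Appearance of the rays}
Fix $T>0$, and consider the vector measure
$$\mathbf T:=(1,V)\,e^{-2\beta t}1_{[0,T]}\,dt\otimes\mu.$$
By \eqref{eq:energy},
$$\operatorname{div}\mathbf T=\delta_0\otimes\mu-e^{-2\beta T}\delta_T\otimes\mu-e^{-2\beta t}1_{[0,T]}\,dt\otimes\sigma.$$
Apply Lemma \ref{l:smirnov}. Since $\mu(\mc H\cup\mc G_d)=0$, almost every curve is the graph of a weak ray on some interval $[0,\tau]$. By Lemma \ref{l:holder}, it is the graph of $t\mapsto\varphi_t(\rho)$. The initial point $\rho$ has law $\mu$.

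Let $E_\rho(t)$ be the conditional probability, given $\rho$, that $\tau>t$. This nonincreasing function is the fraction of energy which survives on the ray from $\rho$. For bounded Borel $\phi$ on $(0,T)\times\Sigma$, Lemma \ref{l:smirnov} gives
\begin{align}
\iint\phi(t,\varphi_t\rho)\,E_\rho(t)\,dt\,d\mu(\rho)&=\iint\phi\,e^{-2\beta t}\,d\mu\,dt,\label{eq:E1}\\
-\iint\phi(t,\varphi_t\rho)\,dE_\rho(t)\,d\mu(\rho)&=\iint\phi\,e^{-2\beta t}\,d\sigma\,dt.\label{eq:E2}
\end{align}

\subsection{Absorption along a ray}
\begin{lemma}\label{l:absorb}
For $\mu$-almost every $\rho$ and all $0<t<T$, we have $E_\rho(t)\leq W_t(\rho)^2$.
\end{lemma}

\begin{proof}
Let $q(t,x,y)\geq0$ be smooth and compactly supported in $(0,T)\times[0,x_0)\times T^*\pM$, with the support of $q|_{x=0}$ over $\{a>0\}$. For a function of bounded variation, let a bar denote the mean of its one-sided limits, so that $d(uv)=\bar u\,dv+\bar v\,du$.

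By \eqref{eq:E2}, on $(0,T)$ the measure $dE_\rho$ is carried by times at which the ray is on the boundary. At those times $\bar\xi=0$. So integrating $d(E_\rho q\xi)$ along the ray and using \eqref{eq:newton}, we find
$$\int q\,\bar E_\rho\,dm_\rho=-\int E_\rho\,(\partial_t+X)(q\xi)\,dt.$$
Integrate in $\rho$, and use \eqref{eq:E1}, \eqref{eq:momentum} and \eqref{eq:E2} in turn:
\begin{align*}
\iint q\,\bar E_\rho\,dm_\rho\,d\mu&=-\iint e^{-2\beta t}(X+2\beta)(q\xi)\,d\mu\,dt\\
&=-\iint q\,\frac{a^2+\theta^2}{2a}\,dE_\rho\,d\mu.
\end{align*}
The map $(t,\rho)\mapsto(t,\varphi_t\rho)$ is a homeomorphism, and $q$ is arbitrary. Hence, for almost every $\rho$,
\begin{equation}\label{eq:law}
-(a^2+\theta^2)\,dE_\rho=2a\,\bar E_\rho\,dm_\rho
\end{equation}
on the set of times at which the ray lies over $\{a>0\}\subset\pM$.

At a transversal reflection, \eqref{eq:law} says that the one-sided limits satisfy
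$$(a^2+\theta^2)(E_--E_+)=2a\theta(E_-+E_+),$$
that is, $E_+=R^2E_-$. On a gliding segment it says that $dE_\rho=-2(\kappa/a)E_\rho\,dt$. At all remaining times $dE_\rho\leq0$, and these times contribute nothing to \eqref{eq:W}. If $E_\rho(t)>0$, integrating $d\log E_\rho$ over $(0,t)$ proves the claim. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
By \eqref{eq:E1} and Lemma \ref{l:absorb}, for almost every $t<T$,
$$e^{-2\beta t}=\int E_\rho(t)\,d\mu(\rho)\leq\sup W_t^2.$$
Since $T$ is arbitrary, \eqref{eq:seq} implies $\beta\geq\mc S$.

Now $A$ is dissipative and commutes with complex conjugation. So if the bound $\|(A-z)U\|\geq c\|U\|$ failed for large $z$ in $\Re z\geq-\beta_0$, there would be a sequence \eqref{eq:seq} with $\beta\leq\beta_0<\mc S$. Thus the bound holds. Since $A$ has compact resolvent, the first two assertions follow.

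The restriction of $A$ to $\ker\Pi$ then has a uniformly bounded resolvent in $\Re z\geq-\beta_0$. On a Hilbert space, the Gearhart--Pr\"uss theorem \cite{Pru} says that the corresponding semigroup is $O(e^{-\beta_0t})$. If also $\beta_0<\mc D$, then $\Pi=0$.
\end{proof}

\section{Existence of slowly decaying waves}\label{s:sharp}

\subsection{Non-glancing trajectories}
Write $\|\cdot\|_{\mathrm{ess}}$ for the norm modulo compact operators.

\begin{lemma}\label{l:beam}
If the ray from $\rho$ is broken on $[0,T]$ and has interior endpoints, then $\|e^{TA}\|_{\mathrm{ess}}\geq W_T(\rho)$.
\end{lemma}

\begin{proof}
We use Ralston's construction of reflected Gaussian beams \cite{Ral}. Along the $j$th segment, it gives a beam $b_je^{i\phi_j/h}$ which solves the wave equation modulo $O(h^\infty)$. Consecutive phases agree to infinite order on $\mathbb R\times\pM$ at the point of reflection. There, the Taylor series of $b_{j+1}|_{\mathbb R\times\pM}$ may be prescribed at each order in $h$.

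At that point, $\partial_t\phi_j=\partial_t\phi_{j+1}=-1$ and $\partial_\nu\phi_j=-\partial_\nu\phi_{j+1}=\theta$. So the leading part of the boundary condition is
$$(\theta-a)b_j-(\theta+a)b_{j+1}=0.$$
Since $\theta+a>0$, the boundary condition can be solved to all orders. The leading amplitude on the reflected ray is $R$ times its value for the Neumann problem, in which energy is conserved. Thus each reflection multiplies the limiting energy by $R^2$.

We remove the $O(h^\infty)$ boundary error by subtracting an $O(h^\infty)$ function with zero trace, and the interior error by Duhamel's formula. This gives unit vectors $U_h\rightharpoonup0$ in $\mathbf H$ with $\|e^{TA}U_h\|\to W_T(\rho)$.
\end{proof}

\subsection{Glancing trajectories}
The coefficient \eqref{eq:R} is discontinuous at $a=\theta=0$. So a broken ray close to a given ray need not have a similar weight, and the approximating rays must be selected.

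\begin{lemma}\label{l:approx}
Assume (i) or (ii) of Theorem \ref{t:main}. Let $\rho\in\Sigma$ and $0<T'<T$. Then the supremum of $W_{T'}$ over broken rays with interior endpoints is at least $W_T(\rho)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray from $\rho$. We may assume that $W_T(\rho)>0$. Choose a closed interval $I\subset(0,T)$, of length greater than $T'$, whose endpoints are not reflection times. The glancing times in $I$ form finitely many disjoint closed intervals, some of which may be points.

On each of these intervals, either $a>0$ throughout or $a=0$ throughout. Otherwise, some zero $t_*$ of $a$ would be an endpoint of a gliding interval on which $a>0$. Under (i), $a=O(|t-t_*|^\infty)$ while $\kappa$ vanishes to finite order. Under (ii), $a=O(|t-t_*|^2)$ and $\kappa>0$. In both cases $\int\kappa/a\,dt=\infty$, contradicting $W_T(\rho)>0$. We call the two kinds of interval \emph{damped} and \emph{undamped}.

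Let $\gamma_\e$ be any broken rays within distance $\e$ of $\gamma$ on $[0,T]$. As $\e\to0$, their reflection times approach the boundary times of $\gamma$. We count only reflections at times in $I$.

Near a transversal reflection of $\gamma$, the ray $\gamma_\e$ has exactly one reflection, and its coefficient converges to that of $\gamma$.

Near a damped interval $I_0$, both $\xi$ and $f$ converge uniformly. By \eqref{eq:newton}, the distribution function of $\sum2\theta_j\delta_{t_j}$ converges uniformly to that of $\kappa1_{I_0}dt$. At these reflections $a$ is bounded below and $\theta_j\to0$ uniformly. Hence
$$-\sum\log|R_j|=(1+o(1))\sum\frac{2\theta_j}{a(y(t_j))}\longrightarrow\int_{I_0}\frac\kappa a\,dt.$$

It remains to choose $\gamma_\e$ so that, summing over reflections near the undamped intervals,
\begin{equation}\label{eq:goal}
\sum(1-R_j^2)\to0.
\end{equation}
The product of these $|R_j|$ then tends to $1$, and restricting to a subinterval of $I$ of length $T'$ proves the lemma. We will use that $1-R^2\leq4a/\theta$.

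\emph{Case (i).} By Lemma \ref{l:holder}, the rays which stay within $\e$ of $\gamma$ fill a set of Liouville measure at least $c\e^{N_0}$, for some $N_0$. By \eqref{eq:leave}, there is $c_1>0$ such that their reflections near undamped intervals lie over
$$Z_\e:=\{x'\in\pM:\ \operatorname{dist}(x',a^{-1}(0))\leq\e^{c_1}\}.$$
The function $1/\theta$ is integrable on $\{r_0>0\}$. So \eqref{eq:santalo} gives
$$\int_{S^*M}\ \sum_{0<t_j<T}1_{Z_\e}(1-R_j^2)\,d\rho'\leq C\sup_{Z_\e}a=O(\e^\infty).$$
Hence some broken ray within $\e$ of $\gamma$ makes this sum $O(\e^\infty)$, which proves \eqref{eq:goal}.

\emph{Case (ii).} If there is an undamped interval, then $\gamma$ is a geodesic $y_0$ of $\pM$, and $a=0$ along it on $I$. Start a ray on $\pM$ with $\theta=\delta^{1/2}$ and $|y(0)-y_0(0)|=O(\delta)$. While it stays near $\mc G$, we have $f\leq-c$, so \eqref{eq:pe} gives $|\dot e|\leq Ce$. Therefore $c\delta\leq e\leq C\delta$ and $x+|y-y_0|=O(\delta)$ on $[0,T]$.

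The ray is thus broken, with every $\theta_j$ comparable to $\delta^{1/2}$. By \eqref{eq:newton} it has $O(\delta^{-1/2})$ reflections. At those in $I$ we have $a=O(\delta^2)$. So the sum in \eqref{eq:goal} is $O(\delta)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:main}}
Lemmas \ref{l:beam} and \ref{l:approx} give $\|e^{TA}\|_{\mathrm{ess}}\geq\sup W_{T+1}$ for every $T>0$. Hence $\alpha\leq\mc S$, and the essential spectral radius of $e^{tA}$ is at least $e^{-t\mc S}$. Since $\Pi$ has finite rank, Theorem \ref{t:upper} shows that it is at most $e^{-t\mc S}$. Finally, $\alpha\leq\mc D$, and $\alpha\geq\min(\mc D,\mc S)$ by Theorem \ref{t:upper}. \qed

Without (i) or (ii), Lemma \ref{l:beam} alone gives the bound $\alpha\leq\mc S'$ stated in the introduction.

\appendix
\section{A model case}\label{s:model}

Let $M$ be the Euclidean unit ball and let $a>0$ be constant. Then $\theta$ is conserved, and chords have length $2\theta$. So
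$$\mc S=\inf_{0<\theta\leq1}\frac1{2\theta}\log\frac{a+\theta}{|a-\theta|}=
\begin{cases}\artanh a,&a\leq a_*,\\ 1/a,&a\geq a_*,\end{cases}$$
where $a_*\approx0.834$ solves $a_*\artanh a_*=1$. Diameters decay most slowly for $a<a_*$, and gliding rays for $a>a_*$. In particular, the Sabine rate is largest at $a_*$, and not at the value $a=1$ which absorbs normally incident waves perfectly.

The term $\mc D$ cannot be dropped from Theorem \ref{t:main}. In dimension three, with $a\leq a_*$, the radial function $\sinh(z|x|)/|x|$ gives an eigenvalue $z\neq0$ when
$$e^{-2z}=-\frac{1+a}{1-a}\cdot\frac{z-(1+a)^{-1}}{z+(1-a)^{-1}}.$$
By Rouch\'e's theorem, there are solutions with $\Im z\to\infty$ and $\Re z\to-\artanh a$. The last fraction has modulus less than $1$ when $\Re z>-a/(1-a^2)$, and $\artanh a<a/(1-a^2)$. So these eigenvalues eventually satisfy $-\Re z<\artanh a$, and $\alpha=\mc D<\mc S$.

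\end{document}
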